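\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}

\newcommand{\A}{{\mathbb A}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\ph}{\varphi}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Symp}{Sp}
\DeclareMathOperator{\Trd}{Trd}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\cha}{char}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem*{maina}{Main Theorem A}
\newtheorem*{mainb}{Main Theorem B}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}

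\begin{document}

\title{On the indivisibility of tame kernels of totally real fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{\bf Introduction}

In this paper, we study the divisibility of the rational number $\zeta_K(-1)$ by a fixed prime $p$, as $K$ runs over the totally real fields of a fixed degree $n$. This number has two arithmetic meanings. Up to an elementary factor, it is the mass of a definite quaternion algebra over $K$. It also determines the odd part of the order of the tame kernel $K_2(O_K)$.

Indeed, by the theorem of Wiles \cite{wiles} on the Birch--Tate conjecture, $|K_2(O_K)|$ equals $w_2(K)\,|\zeta_K(-1)|$ up to a power of $2$. Here $w_2(K)$ is the largest $w$ for which $\Gal(K(\mu_w)/K)$ is killed by $2$. In particular,
\begin{equation}\label{BT}
\ord_p |K_2(O_K)| = \ord_p \zeta_K(-1)\qquad\text{if $p\ge5$ is unramified in $K$.}
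\end{equation}
By analogy with class groups, one expects this valuation to vanish for a positive proportion of fields; see \cite{JKPSZ} for the quadratic case. When $n=2$, the numbers $\zeta_K(-1)$ are Fourier coefficients of an Eisenstein series of weight $\frac52$, \cite{cohen}, and infinite families with $p\nmid\zeta_K(-1)$ have been obtained from the theory of half-integral weight forms modulo $p$, \cite{bruinier}, \cite{byeon}. As far as we know, the existence of infinitely many such fields has been open for every $n\ge3$ and every $p\ge5$. Our first result settles all of these cases.

\begin{maina}
Let $p\ge5$ be a prime and let $n\ge2$. There are infinitely many totally real $S_n$-fields $K$ of degree $n$, unramified at $p$, such that
$$\zeta_K(-1)\in\Z_p^\times\qquad\text{and}\qquad p\nmid |K_2(O_K)|.$$
For large $T$, the number of such fields with $d_K\le T$ is $\gg_{n,p} T^{1/(36n^4)}/(\log T)^2$.
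\end{maina}

The fields are built by induction on $n$, starting from products of fields of smaller degree. The inductive step rests on our second result. It says that two primes of degree one can be replaced by a single ramified prime without increasing $\ord_p\zeta_K(-1)$.

\begin{mainb}
Let $p\ge5$ be a prime, $K$ a totally real \'etale algebra of degree $n\ge2$, and $S$ a finite set of primes. Let $q$ be a sufficiently large prime such that
$$q\not\equiv\pm1 \pmod p\qquad\text{and}\qquad K_q\simeq\Q_q\times\Q_q\times C$$
for some algebra $C$. Then there is a totally real \'etale algebra $K'$ of degree $n$ such that
\begin{enumerate}
\item $K'_\ell\simeq K_\ell$ for all $\ell\in S$,
\item $K'_q\simeq E\times C$, where $E$ is a ramified quadratic extension of $\Q_q$,
\item $\ord_p\zeta_{K'}(-1)\le\ord_p\zeta_K(-1)$, and
\item $d_{K'}\ll_{K,S,p} q^{36n^4}$.
\end{enumerate}
\end{mainb}

The proof uses hermitian matrices of size $n$ over a definite quaternion algebra $B$. When $n=2$, the matrices of trace zero form a quadratic space of dimension five, and the appearance of $\zeta_K(-1)$ in its representation numbers is a classical case of Siegel's formula. For any $n$, a matrix with separable characteristic polynomial $f$ is stabilized by the norm one group of $B\otimes K_f$, where $K_f=\Q[x]/(f)$. Averaging the theta series of the space of hermitian matrices over the unitary group therefore gives a modular form
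\begin{equation}\label{shape}
\Theta(\tau,\ph)=c\sum_f|\zeta_{K_f}(-1)|\,\prod_\ell I_\ell(f,\ph_\ell)\;e(Q(f)\tau).
\end{equation}
Here the $I_\ell$ are orbital integrals and $Q(f)$ is the sum of the squares of the roots of $f$. Many algebras contribute to each Fourier coefficient. We choose $\ph$ so that all of them satisfy (1) and (2), while, at another cusp, the given algebra $K$ is the only one to contribute to a certain coefficient. The $q$-expansion principle then gives (3).

Several ingredients have precedents. The comparison of cusps modulo $p$ is the method used by Bruinier \cite{bruinier} for quadratic fields, and the use of Sturm's bound to count fields is due to Kohnen and Ono \cite{KO}. Masses of embeddings of commutative rings into Jordan algebras were computed by Gross and Gan \cite{GG} in the exceptional case, and our description of orbits follows the pattern of \cite{BG}. The local reduction to $n=2$ is an explicit instance of Harish-Chandra's descent.

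As an application, let $K$ be one of the fields of Main Theorem A. By Deligne and Ribet \cite{DRi}, the numbers
$$\zeta_K(1-k)\prod_{\mathfrak p\mid p}\big(1-N(\mathfrak p)^{k-1}\big),\qquad k\ge2,\quad k\equiv2\pmod{p-1},$$
are values, at points of $p\Z_p$, of a single power series over $\Z_p$. Its value for $k=2$ is a unit, so the series is a unit. Hence all of these $\zeta_K(1-k)$ are $p$-adic units, and this branch of the $p$-adic zeta function of $K$ has $\mu=\lambda=0$.

The method has limits. It says nothing for $p=2$ or $3$, since it needs primes $q\not\equiv\pm1\pmod p$. It does not treat the other branches of the $p$-adic zeta function, since only $\zeta_K(-1)$ occurs in the mass. Finally, the lower bound in Main Theorem A is far from a positive proportion, and we have not tried to optimize its exponent.

\subsection{Notation}
A totally real \'etale algebra $K$ is a finite product of totally real number fields. Its maximal order $O_K$, discriminant $d_K$ and zeta function $\zeta_K$ are the products of those of the factors, and $K_\ell=K\otimes\Q_\ell$. An $S_n$-field is a field of degree $n$ whose Galois closure has group $S_n$.

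Let $e(x)=e^{2\pi ix}$, and let $\psi=\prod\psi_\ell$ be the character of $\A/\Q$ with $\psi_\infty=e$. Thus $\psi_\ell$ has kernel $\Z_\ell$. We write $\cha(\Omega)$ for the characteristic function of a set $\Omega$. Fix an extension of $\ord_p$ to $\overline\Q\subset\C$. For a series $F=\sum a_m\,e(m\tau)$ with algebraic coefficients, put $\ord_pF=\inf_m\ord_pa_m$.

\medskip
\centerline{\Large\bf Part I}

\section{\bf Hermitian matrices and the theta integral}

\subsection{Orbits}
Fix an odd prime $\ell_0$. Let $B$ be the quaternion algebra over $\Q$ ramified at $\ell_0$ and $\infty$, and let $O_B$ be a maximal order. Write $X^*$ for the conjugate transpose of a matrix over $B$, and give the right $B$-module $B^n$ the hermitian form $x^*y$. Set
$$V=\{X\in M_n(B)\mid X^*=X\},\qquad L=V\cap M_n(O_B).$$
The algebraic group $G$ over $\Q$ defined by $g^*g=1$ acts on $V$ by $g\cdot X=gXg^{-1}$. It preserves the positive definite quadratic form
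$$Q(X)=\tfrac12\Trd(X^2)=\sum_iX_{ii}^2+2\sum_{i<j}\Nrd(X_{ij}),$$
whose bilinear form is $(X,Y)=\Trd(XY)$. The lattice $L$ has level $4\ell_0$.

For $\ell\ne\ell_0$, we identify $M_n(O_B)\otimes\Z_\ell$ with $\End(\Lambda)$, where $\Lambda=\Z_\ell^{2n}$. Then $*$ is the adjoint for a perfect alternating form $\langle\ ,\ \rangle$ on $\Lambda$, and $G(\Q_\ell)=\Symp_{2n}(\Q_\ell)$.

The reduced characteristic polynomial of $X\in V$ is the square of a monic polynomial $f_X$ of degree $n$, and $f_X(X)=0$. The roots of $f_X$ are real, and $Q(X)=Q(f_X)$. The coefficients of $f_X$ are polynomials over $\Z$ in the coordinates of $X$ with respect to a basis of $L$. At $\ell\ne\ell_0$, this holds because $f_X$ is the Pfaffian of $\langle(x-X)u,v\rangle$. At the odd prime $\ell_0$, it follows from the same property of $f_X^2$.

\begin{lem}\label{orbits}
Let $k=\Q$ or $\Q_\ell$. Let $f\in k[x]$ be monic and separable of degree $n$, with real roots if $k=\Q$, and put $K_f=k[x]/(f)$. Then
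$$V_f(k)=\{X\in V\otimes k\mid f_X=f\}$$
is a single $G(k)$-orbit. The stabilizer $G_X$ of any of its points is the norm one group of the quaternion algebra $B\otimes K_f$ over $K_f$.
\end{lem}

\begin{proof}
An element $X\in V_f(k)$ makes $(B\otimes k)^n$ a module over $B\otimes K_f$. It is free of rank one, because the reduced characteristic polynomial of $X$ is $f^2$. Since $X$ is self-adjoint, the hermitian form is the trace from $K_f$ to $k$ of a unique $B\otimes K_f$-valued hermitian form. In a basis, the latter is $c\,\bar xy$ with $c\in K_f^\times$, and a change of basis multiplies $c$ by a reduced norm. If $k=\Q_\ell$, every $c$ is a reduced norm. If $k=\Q$, then $c$ is totally positive, so it is a reduced norm by the Hasse--Schilling theorem. We can thus take $c=1$, which gives the transitivity and the stabilizer.

Conversely, the trace of the form $\bar xy$ on $B\otimes K_f$ is nondegenerate, and it is positive definite if $k=\Q$. It has an orthogonal basis over $B\otimes k$, and, by the same facts about norms, an orthonormal one. So $V_f(k)$ is not empty.
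\end{proof}

\subsection{The theta integral at two cusps}
Let $U=\prod U_\ell$ be a compact open subgroup of $G(\A_f)$, and give each $U_\ell$ volume $1$. For a $U$-invariant Schwartz function $\ph=\otimes\ph_\ell$ on $V(\A_f)$, define
$$\Theta(\tau,\ph)=\int_{G(\Q)\backslash G(\A_f)}\ \sum_{X\in V}\ph(g^{-1}\cdot X)\,e(Q(X)\tau)\,dg.$$
Since $G(\R)$ is compact, this is a finite linear combination, with rational coefficients, of theta series.

For a prime $q\nmid2p\ell_0$, the lattice $L_q$ is unimodular. Give it volume $1$, and set
\begin{equation}\label{flat}
\ph_q^\flat(Y)=\int_{V_q}\ph_q(X)\,\psi_q(Q(X-Y))\,dX.
\end{equation}
This operator commutes with $G(\Q_q)$. It makes sense on any quadratic space with a unimodular lattice, and it is compatible with orthogonal sums. It fixes the characteristic function of each coset of the lattice. We write $\ph^\flat$ for the function obtained from $\ph$ by replacing $\ph_q$ with $\ph_q^\flat$.

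\begin{prop}\label{cusps}
Suppose that $\ph$ is integer valued, supported in $R^{-1}\widehat L$ and invariant under translation by $R\widehat L$, for a positive integer $R$.

{\rm(i)} We have $\ord_p\Theta(\tau,\ph)\le\ord_p\Theta(\tau,\ph^\flat)$.

{\rm(ii)} If $\Theta(\tau,\ph)\ne0$, then $\ord_p\Theta(\tau,\ph)$ is attained by the coefficient of $e(m\tau)$ for some $m\ll_{n,\ell_0}R^6$.
\end{prop}

\begin{proof}
We use two facts about a nonzero holomorphic modular form $F$ of integral weight $k$ on $\Gamma(N)$ with rational Fourier coefficients. First, if $\gamma\in\SL_2(\Z)$ is congruent to $1$ modulo the $p$-part of $N$, then $\ord_p(F|\gamma)\ge\ord_pF$, \cite[VII, Corollaire 3.12]{DRa}. Second, $\ord_pF$ is attained at an exponent $m\le\frac k{12}[\SL_2(\Z):\Gamma(N)]$, \cite{sturm}.

Suppose that $\dim V$ is even, and let $\omega$ be the Weil representation of $\SL_2(\A_f)$ on $S(V(\A_f))$, \cite{weil}. The function $\ph$ is fixed by the principal congruence subgroup of level $N=4\ell_0R^2$, the level of $RL$. Thus $\Theta(\tau,\ph)$ has weight $\frac12\dim V$ on $\Gamma(N)$, and (ii) follows. For $\gamma\in\SL_2(\Z)$, we have
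$$\Theta(\tau,\ph)|\gamma=\Theta(\tau,\omega(\gamma)^{-1}\ph).$$
In the product
$$\gamma_0=\begin{pmatrix}1&0\\1&1\end{pmatrix}
=\begin{pmatrix}1&1\\0&1\end{pmatrix}\begin{pmatrix}0&-1\\1&0\end{pmatrix}\begin{pmatrix}1&1\\0&1\end{pmatrix},$$
the outer factors act on $S(V_q)$ by multiplication by $\psi_q(Q(X))$. The middle factor acts by the Fourier transform with kernel $\psi_q(-(X,Y))$, the Weil index being $1$. Hence $\gamma_0$ acts by (\ref{flat}). Choose $\gamma$ congruent to $\gamma_0^{-1}$ modulo the $q$-part of $N$ and to $1$ modulo the rest of $N$. Then $\Theta(\tau,\ph)|\gamma=\Theta(\tau,\ph^\flat)$, which gives (i).

If $\dim V$ is odd, apply the same argument to $V\oplus\Q$, with the form $Q(X)+x^2$ and the function $\ph\otimes\cha(\widehat\Z)$. This multiplies both series by $1+2\sum_{x\ge1}e(x^2\tau)$. It changes neither their valuations nor the first exponents at which these are attained.
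\end{proof}

\section{\bf Counting}

Let $f\in\Q_\ell[x]$ be monic and separable of degree $n$, and let $X\in V_f(\Q_\ell)$. By Lemma~\ref{orbits}, $G_X(\Q_\ell)$ is a product of compact groups and of groups $\SL_2(F)$, for local fields $F$. Every compact subgroup of $\SL_2(F)$ lies in a $\GL_2(F)$-conjugate of $\SL_2(O_F)$. So all maximal compact subgroups of $G_X(\Q_\ell)$ have the same volume, which we take to be $1$. Define
\begin{equation}\label{orbital}
I_\ell(f,\ph_\ell)=\int_{G_X(\Q_\ell)\backslash G(\Q_\ell)}\ph_\ell(g^{-1}\cdot X)\,dg
=\sum_{Y\in U_\ell\backslash V_f(\Q_\ell)}\frac{\ph_\ell(Y)}{\vol(G_Y(\Q_\ell)\cap U_\ell)}.
\end{equation}
The sum has finitely many nonzero terms, and each denominator is the reciprocal of a positive integer. In particular,
\begin{equation}\label{integral}
I_\ell(f,\ph_\ell)\in\Z\qquad\text{if $\ph_\ell$ is integer valued.}
\end{equation}

\begin{prop}\label{counting}
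Suppose that $f_X$ has $n$ distinct roots in $\Q_{\ell_0}$ for every $X$ in the support of $\ph_{\ell_0}$. Then {\rm(\ref{shape})} holds with $c=2^{-n}(\ell_0-1)^n$. The sum runs over the monic $f\in\Q[x]$ of degree $n$ with $n$ distinct real roots.
\end{prop}

\begin{proof}
Only matrices with separable $f_X$ contribute to $\Theta(\tau,\ph)$. By Lemma~\ref{orbits}, the contribution of $V_f(\Q)$ unfolds to
$$\vol\big(G_X(\Q)\backslash G_X(\A_f)\big)\,\prod_\ell I_\ell(f,\ph_\ell)\;e(Q(f)\tau).$$
Let $H$ be a totally definite quaternion algebra over a totally real field $F$, and give volume $1$ to the norm one group of a maximal order of $H\otimes\A_f$. The mass formula, \cite{vigneras}, states that
$$\vol\big(H^1\backslash(H\otimes\A_f)^1\big)=2^{-[F:\Q]}\,|\zeta_F(-1)|\prod_{\mathfrak p}(N(\mathfrak p)-1),$$
where $\mathfrak p$ runs over the finite primes ramified in $H$. Apply this to each factor of $K_f$. If $f$ contributes, then $\ell_0$ splits completely in $K_f$, and $B\otimes K_f$ is ramified at exactly the $n$ finite primes above $\ell_0$.
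\end{proof}

The next lemma provides test functions that single out a given polynomial.

\begin{lem}\label{isolate}
Let $U_\ell$ be the stabilizer of $O_B^n\otimes\Z_\ell$. Let $f\in\Z_\ell[x]$ be monic and separable of degree $n$, with discriminant of valuation $\delta$. If $\ell=\ell_0$, assume that $f$ splits over $\Q_\ell$.

{\rm(i)} If $\delta=0$, then $I_\ell(f,\cha(L_\ell))=1$.

{\rm(ii)} For each $k>2\delta$, there is a $U_\ell$-stable union $\Omega\subset L_\ell$ of cosets of $\ell^kL_\ell$ such that $I_\ell(f,\cha(\Omega))=1$ and, for all $X\in\Omega$,
$$f_X\equiv f\pmod{\ell^k}\qquad\text{and}\qquad K_{f_X}\simeq K_f.$$
\end{lem}

\begin{proof}
Let $O$ be the maximal order of $K_f$. Call $X\in V_f(\Q_\ell)$ \emph{maximal} if the resulting action of $O$ preserves $O_B^n\otimes\Z_\ell$. We claim that the maximal elements form a single $U_\ell$-orbit, whose denominator in (\ref{orbital}) is $1$.

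If $\ell\ne\ell_0$, a maximal element makes $\Lambda$ a free $O$-module of rank two. The form $\langle\ ,\ \rangle$ is then the trace of a perfect alternating $O$-bilinear form with values in the inverse different. The inverse different is principal, so such a structure exists and is unique up to isomorphism. Its automorphism group is $\SL_2(O)$.

If $\ell=\ell_0$, the idempotents of $O=\Z_\ell^n$ split $O_B^n\otimes\Z_\ell$ into an orthogonal sum of unimodular lattices of rank one. Each has a generator of length $1$, since every unit of $\Z_\ell$ is a reduced norm. So a maximal element is $U_\ell$-conjugate to the diagonal matrix of the roots of $f$, whose full stabilizer lies in $U_\ell$. This proves the claim.

If $\delta=0$, then $O=\Z_\ell[x]/(f)$, every element of $V_f(\Q_\ell)\cap L_\ell$ is maximal, and (i) follows.

For (ii), let $\Omega$ be the set of $X\in L_\ell$ congruent modulo $\ell^k$ to a maximal element $Y$. Every element of $O$ has the form $\ell^{-\delta}P(x)$ with $P\in\Z_\ell[x]$, and then $P(X)\equiv P(Y)\equiv0\pmod{\ell^\delta}$. So every $X\in\Omega$ with $f_X=f$ is maximal, and $I_\ell(f,\cha(\Omega))=1$. The congruence $f_X\equiv f$ is clear. Since $k>2\delta$, Hensel's lemma gives, for each root $\alpha$ of $f$, a unique root $\beta$ of $f_X$ with $|\beta-\alpha|<|f'(\alpha)|$. As $|f'(\alpha)|\le|\alpha-\alpha'|$ for every other root $\alpha'$ of $f$, the map $\alpha\mapsto\beta$ is a Galois equivariant bijection. Hence $K_{f_X}\simeq K_f$.
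\end{proof}

\section{\bf Computation of an orbital integral}\label{local}

In this section, $q>n$ is a prime not dividing $2p\ell_0$, and $C$ is an unramified \'etale $\Q_q$-algebra of degree $n-2$, so that $C=0$ if $n=2$. We construct a function $\ph_q$ supported on matrices that generate a ramified algebra. We then compute an orbital integral of $\ph_q^\flat$ at a matrix that generates $\Q_q\times\Q_q\times C$.

\subsection{Reduction to the case $n=2$}
Since $q>n$, there is a unit $z\in O_C$ whose characteristic polynomial is separable modulo $q$. Then $O_C=\Z_q[z]$. Write $\Lambda=\Lambda'\perp\Lambda''$, where $\Lambda'=\Z_q^4$ and where $\Lambda''=O_C^2$ carries the form $\tr_{C/\Q_q}\circ\det$. Let $Z\in L_q$ act by $0$ on $\Lambda'$ and by $z$ on $\Lambda''$.

Let $V_0\subset V_q$ consist of the elements of trace zero that vanish on $\Lambda''$. On $\Lambda'$, such an element has the form
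$$X_0=\begin{pmatrix}a&b\\ \bar b&-a\end{pmatrix},\qquad a\in\Q_q,\quad b\in M_2(\Q_q).$$
Its square is the scalar $d(X_0)=a^2+\det b$, and $Q(X_0)=2d(X_0)$. The lattice $L_0=V_0\cap L_q$ is unimodular, so $L_q=L_0\perp L_1$ with $L_1$ unimodular. The $L_0$-component of an element of $L_q$ is the trace zero part of its $\End(\Lambda')$-block.

Let $U(q^4)\subset\Symp(\Lambda)$ be the principal congruence subgroup of level $q^4$, and take
$$U_q=\big(\Symp(\Lambda')\times\SL_2(O_C)\big)\cdot U(q^4).$$
The first factor is the centralizer of $Z$ in $\Symp(\Lambda)$. Call $\xi\in S(V_0)$ \emph{admissible} if it is invariant under $\Symp(\Lambda')$, supported in $q^{-2}L_0$, and invariant under translation by $q^2L_0$. For such a $\xi$, put
$$\tilde\xi=\xi\otimes\cha(q^{-4}Z+L_1)\in S(V_q).$$
For $t\ne0$, let $I_0(t,\xi)$ be the integral (\ref{orbital}) of $\xi$ over the quadric $d=t$, for the group $\Symp_4(\Q_q)$ and its subgroup $\Symp(\Lambda')$. For $\beta\in C$, write $h_\beta$ for its characteristic polynomial.

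\begin{lem}\label{descent}
Let $\xi$ be admissible.

{\rm(i)} The function $\tilde\xi$ is $U_q$-invariant.

{\rm(ii)} Every $X$ in the support of $\tilde\xi$ is $U_q$-conjugate to an element
\begin{equation}\label{normal}
(s+X_0)\oplus\beta,\qquad s\in\Z_q,\quad \xi(X_0)\ne0,\quad\beta\in q^{-4}z+O_C.
\end{equation}
In particular, $f_X=((x-s)^2-d(X_0))\,h_\beta(x)$.

{\rm(iii)} Let $f=((x-s)^2-t)\,h_\beta(x)$, with $s$ and $\beta$ as in {\rm(\ref{normal})} and $0\ne t\in q^{-4}\Z_q$. Then $I_q(f,\tilde\xi)=I_0(t,\xi)$.
\end{lem}

\begin{proof}
(i) Invariance under the centralizer of $Z$ is clear. If $u=1+q^4A\in U(q^4)$ and $X\in q^{-4}Z+q^{-2}L_q$, then
$$uXu^{-1}-X=q^4[A,X]\,u^{-1}\equiv[A,Z]\pmod{q^2\End(\Lambda)}.$$
The $\End(\Lambda')$-block of $[A,Z]$ vanishes. So the difference lies in $q^2L_0+L_1$, and $\tilde\xi$ is invariant under translation by this lattice.

(ii) Over an unramified extension of $\Z_q$, the operator $A\mapsto[A,Z]$ on $\End(\Lambda)$ is diagonalizable, and its nonzero eigenvalues are units. It exchanges $L_q$ and the Lie algebra $\mathfrak g$ of $\Symp(\Lambda)$. Hence
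$$L_q=L_q^Z\oplus[\mathfrak g,Z],$$
where $L_q^Z=\Z_q\oplus L_0\oplus O_C$ consists of the elements commuting with $Z$. Suppose that
$$q^4X=W+q^k[A,Z],\qquad W\in L_q^Z,\quad W\equiv Z\!\!\pmod q,\quad A\in\mathfrak g,\quad k\ge4.$$
This holds with $k=4$ on the support of $\tilde\xi$. Conjugation by $\exp(-q^kA)$ makes $q^4X$ congruent to $W$ modulo $q^{k+1}$, so it gives an expression of the same kind with $k+1$ in place of $k$. In the limit, we obtain a $U(q^4)$-conjugate of $X$ that commutes with $Z$. It lies in the support of $\tilde\xi$ by (i), so it has the form (\ref{normal}).

(iii) The roots of $h_\beta$ are distinct and have valuation $-4$, while those of the quadratic factor have valuation at least $-2$. So $f$ is separable, and an element (\ref{normal}) with polynomial $f$ has the given $s$, the given $h_\beta$, and $d(X_0)=t$. It also has the given $\beta$, by Hensel's lemma applied to $q^4\beta$.

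Choose $P\in\Q_q[x]$ divisible by $(x-s)^2-t$ and with $P(\beta)=z$. Then $P(X)=Z$ for all of these elements $X$. Hence an element of $U_q$ that carries one of them to another centralizes $Z$. It follows that the $U_q$-orbits contributing to $I_q(f,\tilde\xi)$ correspond bijectively to the $\Symp(\Lambda')$-orbits contributing to $I_0(t,\xi)$. The stabilizers differ by the factor $\SL_2(O_C)$, which has volume $1$.
\end{proof}

\subsection{The quinary space}
From now on, $\xi$ is the admissible function
$$\xi=\cha\{X_0\in L_0\mid\ord_qd(X_0)=1\},$$
and $\ph_q=\tilde\xi$. Since $Q$ is integral on $L_0$, we have
$$\xi^\flat(Y)=\psi_q(Q(Y))\,\hat\xi(Y),\qquad\hat\xi(Y)=\int_{L_0}\xi(X)\,\psi_q(-(X,Y))\,dX.$$
This shows that $\xi^\flat$ is supported in $q^{-2}L_0$. By (\ref{flat}), it inherits the invariance properties of $\xi$, so it is admissible. Since (\ref{flat}) fixes $\cha(q^{-4}Z+L_1)$, we have $\ph_q^\flat=\widetilde{\xi^\flat}$.

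\begin{lem}\label{quinary}
If $t=q^{-2}u^2$ with $u\in\Z_q^\times$, then
$$I_0(t,\hat\xi)=-q^{-6}(q-1)^3(q+1).$$
\end{lem}

\begin{proof}
The number of $b\in M_2(\F_q)$ with a given determinant is $q^3-q$ if that determinant is nonzero, and $q^3-q+q^2$ otherwise. So, on $L_0/qL_0$, the equation $d=u^2$ has $q^4+q^2$ solutions, and $d=0$ has $q^4-1$ nonzero solutions.

The part of the quadric $d=t$ in $q^{-2}L_0$ is the union of $\Omega_1$, its intersection with $q^{-1}L_0$, and the complement $\Omega_2$. By Lemma~\ref{isolate}(i) for $n=2$, applied to $q\Omega_1$, the set $\Omega_1$ has measure $1$. The invariant measure on the quadric is proportional to the fiber measure of the map $d$. In the fiber measure, $q\Omega_1$ has volume $q^{-4}(q^4+q^2)$, and $q^2\Omega_2$ has volume $q^{-4}(q^4-1)$. Scaling by $q^{-1}$ multiplies the fiber measure by $q^{5-2}$. Hence $\Omega_2$ has measure
$$q^3\,\frac{q^4-1}{q^4+q^2}=q^3-q.$$

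Let $Y\in\Omega_1$. This set is a single $\Symp(\Lambda')$-orbit, so we may assume that $qY$ has coordinates $(a,b)=(u,0)$. The function $\xi$ is supported on the cosets of $qL_0$ that are nonzero and isotropic modulo $q$. On each of them, it has average $1-q^{-1}$. Summing over $b$ first, we obtain
\begin{align*}
\hat\xi(Y)&=q^{-5}(1-q^{-1})\Big(q^2-1+(q^3-q)\sum_{a\bmod q}\psi_q(-4au/q)\Big)\\
&=q^{-6}(q-1)(q^2-1).
\end{align*}

Let $Y\in\Omega_2$, and put $Y'=q^2Y$. This is a primitive vector of $L_0$ with $Q(Y')\equiv0\pmod{q^2}$. Consider a coset $X+qL_0$ with $X$ primitive and not proportional to $Y'$ modulo $q$. There is a $W\in L_0$ with $(X,W)\equiv0$ and $(Y',W)\not\equiv0\pmod q$. On this coset, translation by $qW$ preserves $\xi$ and multiplies the character by a nontrivial root of unity. So the coset contributes $0$.

The remaining primitive classes modulo $q^2$ are $X=jY'+qW$, with $1\le j<q$ and $W\in L_0/qL_0$. For these,
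$$Q(X)\equiv jq\,(Y',W),\qquad(X,Y')\equiv q\,(Y',W)\pmod{q^2}.$$
Thus $\xi(X)=1$ exactly when $(Y',W)\not\equiv0\pmod q$, and the sum of the character over these $W$ is $-q^4$. Therefore
$$\hat\xi(Y)=-q^{-10}(q-1)\,q^4=-q^{-6}(q-1).$$
Adding the contributions of $\Omega_1$ and $\Omega_2$ gives $q^{-6}(q-1)\big((q^2-1)-(q^3-q)\big)$, which is the stated value.
\end{proof}

\begin{prop}\label{atq}
{\rm(i)} If $\ph_q(X)\ne0$, then $K_{f_X}\simeq E\times C$, with $E/\Q_q$ ramified quadratic.

{\rm(ii)} Let $f$ be the characteristic polynomial of an element of $\Q_q\times\Q_q\times C$ that is congruent to $(q^{-1},-q^{-1},q^{-4}z)$ modulo the maximal order. Then $f$ is separable. If $q\not\equiv\pm1\pmod p$, then
$$\ord_pI_q(f,\ph_q^\flat)=0.$$
\end{prop}

\begin{proof}
Part (i) follows from Lemma~\ref{descent}(ii), with $E=\Q_q(\sqrt{d(X_0)})$. In (ii), $f$ has the form required in Lemma~\ref{descent}(iii), with $t=q^{-2}u^2$ for a unit $u$. Hence
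$$I_q(f,\ph_q^\flat)=I_0(t,\xi^\flat)=-\psi_q(2t)\,q^{-6}(q-1)^3(q+1),$$
by Lemma~\ref{quinary}.
\end{proof}

\medskip
\centerline{\Large\bf Part II}

\section{\bf The main inequality for $\ord_p\zeta_K(-1)$}

In this section, we assemble the local test functions and compare the two cusps.

\begin{proof}[Proof of Main Theorem B]
The Galois closure of $K$ is totally real, so it does not contain $\mu_p$. By the Chebotarev density theorem, there is an odd prime $\ell_0\not\equiv1\pmod p$ that splits completely in $K$. We use this prime to define $B$, and we add it to $S$. The constant $c$ of Proposition~\ref{counting} is then a $p$-adic unit. Implied constants below depend only on $K$, $S$ and $p$. We assume that $q>n$, that $q\notin S$, and that $q\nmid2p\,d_K$. In particular, $C$ is unramified.

Choose $z$, $U_q$ and $\ph_q$ as in Section~\ref{local}. Choose $\alpha\in q^{-4}O_K$ whose image in $K_q$ is congruent to $(q^{-1},-q^{-1},q^{-4}z)$ modulo $O_K\otimes\Z_q$. This condition depends only on $\alpha$ modulo $O_K$, so we may assume that all real conjugates of $\alpha$ are $O(1)$. Let $f$ be the characteristic polynomial of $\alpha$. It is separable by Proposition~\ref{atq}, so $K_f\simeq K$. The discriminant $D$ of $q^4\alpha$ is a nonzero integer with $|D|\ll q^{4n(n-1)}$.

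Let $g\in\R[x]$ be any monic polynomial of degree $n$ with real roots and with $Q(g)=Q(f)$. Its roots are $O(1)$. So the coefficients of $g-f$ are bounded in absolute value by a constant $c_1$ independent of $q$. Choose an integer $M>c_1q^{4n}$, prime to $q$, such that
$$\ord_\ell M>2\ord_\ell D\qquad\text{for every $\ell\ne q$ that lies in $S$ or divides $D$.}$$
Multiplying the least integer with these divisibility properties by a power of $\ell_0$, we can arrange that
$$M\ll|D|^3q^{4n}\ll q^{12n^2-8n}.$$

For $\ell\ne q$, let $U_\ell$ be as in Lemma~\ref{isolate}. For $\ell\mid M$, let $\ph_\ell$ be the function $\cha(\Omega)$ attached there to $f$, with $k=\ord_\ell M$. For $\ell\nmid qM$, let $\ph_\ell=\cha(L_\ell)$. Then
\begin{equation}\label{ones}
I_\ell(f,\ph_\ell)=1\qquad\text{for all $\ell\ne q$.}
\end{equation}
Proposition~\ref{counting} applies to both $\ph=\otimes\ph_\ell$ and $\ph^\flat$. Both functions are supported in $q^{-4}\widehat L$. Proposition~\ref{cusps} applies to $\ph$ with $R=q^4M\ll q^{12n^2}$.

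Suppose that a polynomial $g$ contributes to the coefficient of $e(Q(f)\tau)$ in $\Theta(\tau,\ph^\flat)$. Then $q^{4n}(g-f)$ has integer coefficients. These are divisible by $M$, by Lemma~\ref{isolate}(ii), and they are at most $c_1q^{4n}<M$ in absolute value. So $g=f$. By (\ref{ones}), the coefficient in question is
$$c\,|\zeta_K(-1)|\,I_q(f,\ph_q^\flat).$$
Propositions~\ref{cusps}(i) and \ref{atq}(ii) now give
\begin{equation}\label{main}
\ord_p\Theta(\tau,\ph)\le\ord_p\Theta(\tau,\ph^\flat)\le\ord_p\zeta_K(-1).
\end{equation}

In particular, $\Theta(\tau,\ph)\ne0$. By Proposition~\ref{cusps}(ii), it has a coefficient of valuation at most $\ord_p\zeta_K(-1)$ at an exponent $m\ll q^{72n^2}$. By Proposition~\ref{counting} and (\ref{integral}), this coefficient is $c$ times an integral linear combination of numbers $\zeta_{K_g}(-1)$. Hence there is a polynomial $g$, with distinct real roots, such that
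$$Q(g)=m,\qquad\prod_\ell I_\ell(g,\ph_\ell)\ne0,\qquad\ord_p\zeta_{K_g}(-1)\le\ord_p\zeta_K(-1).$$
Set $K'=K_g$, so that (3) holds. For each $\ell$, we have $g=f_X$ for some $X$ in the support of $\ph_\ell$. So (1) follows from Lemma~\ref{isolate}(ii), and (2) from Proposition~\ref{atq}(i). Finally, $q^4x$ is an integral generator of $K'$ whose conjugates are at most $q^4\sqrt m$ in absolute value. Thus
$$d_{K'}\le(2q^4\sqrt m)^{n(n-1)}\ll q^{(36n^2+4)n(n-1)}\le q^{36n^4},$$
which is (4).
\end{proof}

\begin{rem}
The congruence condition on $q$ cannot be dropped. Take $p=5$ and $K=\Q(\sqrt5)$, so that $\zeta_K(-1)=\frac1{30}$. The primes that split in $K$ are exactly those with $q\equiv\pm1\pmod5$. For every other real quadratic field $K'$, we have $5\nm w_2(K')$, and hence $\ord_5\zeta_{K'}(-1)\ge0$.
\end{rem}

\section{\bf Fields with Galois group $S_n$}

It remains to choose $K$, $S$ and $q$ so that conditions (1) and (2) force $K'$ to be an $S_n$-field.

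\begin{proof}[Proof of Main Theorem A]
Call a totally real \'etale algebra $K$ \emph{good} if it is unramified at $p$ and $\ord_p\zeta_K(-1)\le0$. By (\ref{BT}), a good field satisfies $\zeta_K(-1)\in\Z_p^\times$ and $p\nmid|K_2(O_K)|$. Products of good algebras are good, and $\Q$ is good because $\zeta(-1)=-\frac1{12}$.

If $K$ is good and $p\in S$, the algebra $K'$ of Main Theorem B is good. Moreover, the Galois closure of $K$ is unramified at $p$, and so is linearly disjoint from $\Q(\mu_p)$. Since $p\ge5$, each of its Frobenius classes therefore occurs for a positive density of primes $q\not\equiv\pm1\pmod p$.

We show, by induction on $n$, that there is a set of primes $q$ of positive density, for each of which there is a good $S_n$-field $K'$ ramified at $q$ with $d_{K'}\ll q^{36n^4}$.

For $n=2$, take $K=\Q\times\Q$ and $S=\{p\}$. Then $K'$ is ramified at $q$, so it is a quadratic field.

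For $n=3$, take $K=\Q(\cos\frac{2\pi}9)$. Let $\chi$ be the character modulo $9$ with $\chi(2)=\rho$, a primitive cube root of unity. Then
$$L(-1,\chi)=-\frac1{18}\sum_{a=1}^8\chi(a)\,a^2=-\frac{65+53\rho+41\rho^2}{18}=-\frac23\,(2+\rho).$$
Hence $\zeta_K(-1)=-\frac1{12}\,|L(-1,\chi)|^2=-\frac19$, and $K$ is good. Take $S=\{2,p\}$, and let $q$ split completely in $K$. Since $2$ is inert in $K$, it is inert in $K'$, so $K'$ is a field. The inertia group at $q$ is generated by a transposition, so $K'$ is an $S_3$-field.

For $n\ge4$, let $K_1$ be a good $S_{n-1}$-field, and let $r$ be a prime inert in $K_1$. Take $K=K_1\times\Q$ and $S=\{p,r\}$. Let $q$ be unramified in $K_1$, with residue degrees $(1,n-2)$. Then $K'$ has local degrees $(1,n-1)$ at $r$ and $(2,n-2)$ at $q$. A proper factor of $K'$ would have degree in $\{1,n-1\}\cap\{2,n-2\}$, which is empty. So $K'$ is a field. Its Galois group is transitive and contains an $(n-1)$-cycle, so it is doubly transitive. It also contains a transposition, coming from inertia at $q$. It is therefore $S_n$, and the induction is complete.

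For large $T$, the construction gives a field with $d_{K'}\le T$ for $\gg T^{1/(36n^4)}/\log T$ primes $q$. Each such field is ramified at $O(\log T)$ primes. This yields the lower bound in Main Theorem A.
\end{proof}

\end{document}
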